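# On the minimal number of stages of Runge–Kutta methods

Claude

*Autonomous unpublished manuscript*

**Abstract.** The minimal number of stages of an explicit Runge–Kutta method is shown to be exactly $15$ for order $10$, at least $13$ for order $9$, and between $p^{3/2}/16$ and $9p^{3/2}$ for every order $p$.

**Keywords:** explicit Runge–Kutta methods, order barriers, minimal number of stages

**MSC Classification:** 65L05, 65L06

One step of an explicit $s$-stage Runge–Kutta method for a system $\mathrm d\boldsymbol x/\mathrm dt=\boldsymbol f(t,\boldsymbol x)$ is

$$\boldsymbol F_i=\boldsymbol f\Bigl(t+c_ih,\ \boldsymbol x(t)+h\sum_{j<i}a_{ij}\boldsymbol F_j\Bigr),\quad 1\le i\le s,\qquad \tilde{\boldsymbol x}(t+h)=\boldsymbol x(t)+h\sum_{j=1}^s b_j\boldsymbol F_j,$$

where the coefficients are real and $c_i=\sum_j a_{ij}$. The method has order $p$ if $\tilde{\boldsymbol x}(t+h)-\boldsymbol x(t+h)=\mathcal O(h^{p+1})$ for every smooth $\boldsymbol f$. Let $s_{\min}(p)$ be the least $s$ for which such a method exists.

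For $p=1,\dots,8$ its values are $1,2,3,4,6,7,9,11$, and $s_{\min}(p)\ge p+3$ for larger $p$ (Butcher, 1965, 1985). The excess $s_{\min}(p)-p$ grows at least logarithmically (Butcher, 1975).

A $13$-stage method of order $9$ was found numerically by Khashin (2009). For order $10$ the number of stages went down from $18$ (Curtis, 1975) to $17$ (Hairer, 1978), $16$ (Zhang, 2024, numerically), and $15$ (Stepanov, 2025). The known constructions for general $p$ are quadratic. For even $p$, extrapolation needs $p^2/4+1$ stages (Gragg, 1965), and the methods of He and Huang (2026) need $(p^2-2p+8)/4$.

This work proves that Stepanov's methods have the fewest stages possible, and determines the growth rate of $s_{\min}$:

$$s_{\min}(10)=15,\qquad s_{\min}(9)\ge13,\qquad \tfrac1{16}\,p^{3/2}\le s_{\min}(p)\le 9\,p^{3/2}\quad\text{for all }p\ge1 .$$

Section 1 translates a part of the order conditions into statements about spaces of polynomials. Section 2 describes these spaces for the first stages of a method, and Section 3 applies the description to orders $9$ and $10$. The lower and upper bounds for arbitrary order are proved in Sections 4 and 5. Section 6 compares the results with the earlier ones.

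## 1 Order conditions and spaces of polynomials

Let $P_k$ be the space of real polynomials in $\theta$ of degree at most $k$, and put $Z_k=\theta P_{k-1}$, $\bar Z_k=(1-\theta)P_{k-1}$. Orthogonality refers to $\langle\varphi,\chi\rangle=\int_0^1\varphi\chi\,\mathrm d\theta$. The operator $I\varphi=\int_0^\theta\varphi$ has the adjoint $I^*\chi=\int_\theta^1\chi$. For $q\ne0$ the polynomial $(1-\theta)q$ is orthogonal neither to $q$ nor to $\theta q$. Hence

$$P_{k-1}\cap\bar Z_k^{\perp}=Z_k\cap\bar Z_k^{\perp}=\{0\},\tag{1}$$

and the same holds with $Z_k$ and $\bar Z_k$ exchanged.

Let $\boldsymbol A=[a_{ij}]$ and $\boldsymbol C=\operatorname{diag}(c_i)$. Let $\boldsymbol b$ be the row of weights and $\boldsymbol 1$ the column of ones. A method has order $p$ exactly when $\boldsymbol b\,\boldsymbol\Phi(\mathrm t)=1/\mathrm t!$ for all rooted trees with $|\mathrm t|\le p$ (Butcher, 2016, s. 315). Here $\boldsymbol\Phi(\bullet)=\boldsymbol 1$, and $\boldsymbol\Phi([\mathrm t_1\dots\mathrm t_n])$ is the element-wise product of the vectors $\boldsymbol A\boldsymbol\Phi(\mathrm t_i)$.

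If $w$ is a word of length $k$ in two letters, then induction on $k$ gives a tree with $k+1$ vertices such that $w(\boldsymbol A,\boldsymbol C)\boldsymbol 1=\boldsymbol\Phi(\mathrm t)$ and $w(I,\theta)1=(k+1)\theta^k/\mathrm t!$. A method of order $p$ therefore satisfies

$$\boldsymbol b\,w(\boldsymbol A,\boldsymbol C)\boldsymbol 1=\langle 1,\,w(I,\theta)1\rangle\tag{2}$$

for every non-commutative polynomial $w$ of degree less than $p$. The lower bounds use no other order conditions. As $\boldsymbol A^s=0$, eq. (2) gives $s\ge p$.

**Definition 1.** A *triple* $(\boldsymbol A,\boldsymbol C,\boldsymbol u)$ consists of a strictly lower triangular $s\times s$ matrix, a matrix $\boldsymbol C=\operatorname{diag}(c_i)$, and a column vector. For $0\le m\le s$ and $k\ge0$ let

$$N^m_k=\bigl\{\,w(I,\theta)1\ \big|\ \deg w\le k,\ \text{the first $m$ components of } w(\boldsymbol A,\boldsymbol C)\boldsymbol u\text{ vanish}\,\bigr\}.$$

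The stage $m$ *cuts the level* $k$ if $N^m_k\ne N^{m-1}_k$.

Counting vectors whose first or last components vanish goes back to Butcher (1965). Related filtrations of $\mathbf R^s$ are used by Khashin (2009) and Stepanov (2025).

Let $\omega_m$ be the monic polynomial whose zeros are simple and are the distinct numbers among $c_1,\dots,c_m$.

**Statement 1.1.** For any triple:

- (a) $N^0_k=P_k$, $N^m_k\subseteq N^m_{k+1}$, and $N^m_k$ is a subspace of $N^{m-1}_k$ of codimension at most $1$.
- (b) $IN^{m-1}_k\subseteq N^m_{k+1}$.
- (c) If a polynomial $\omega$ vanishes at $c_{m+1},\dots,c_{m'}$, then $\omega N^m_k\subseteq N^{m'}_{k+\deg\omega}$. In particular, $\omega_m\in N^m_{\deg\omega_m}$.
- (d) If the stage $m$ cuts the level $l$, then $N^m_k=N^{m-1}_k\cap N^m_l$ for all $k\le l$.
- (e) $Z_k\subseteq N^k_k$ for $k\le s$.

*Proof:* Part (a) is immediate. Parts (b) and (c) hold because $\boldsymbol A$ is strictly lower triangular and $\boldsymbol C$ is diagonal.

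For (d), suppose that $\varphi\in N^{m-1}_k\cap N^m_l$ is not in $N^m_k$. The difference of the two representations of $\varphi$ is a $w$ of degree at most $l$ with $w(I,\theta)1=0$, such that the first non-zero component of $w(\boldsymbol A,\boldsymbol C)\boldsymbol u$ is the $m$th. Adding multiples of this $w$ shows that $N^{m-1}_l=N^m_l$, a contradiction.

Part (e) is proved by induction, starting from $\theta=I1\in N^1_1$. For $k\ge2$ the space $N^k_k$ contains $IZ_{k-1}=\theta^2P_{k-2}$. It also contains a polynomial with a simple zero at $0$, namely $(\theta-c_k)\theta$ if $c_k\neq0$, and $\omega_k$ if $c_k=0$. $\Box$

A method gives two triples. The first is $(\boldsymbol A,\boldsymbol C,\boldsymbol 1)$, and its spaces are denoted by $N^m_k$. The second is $(\boldsymbol A^{\mathrm T},\mathbf{Id}-\boldsymbol C,\boldsymbol b^{\mathrm T})$ with the stages numbered backwards. Its spaces, after the substitution $\theta\mapsto1-\theta$, are denoted by $\bar N^m_k$. This is a version of the dual method of Stepanov (2025, s. 3) that needs no assumptions on the weights.

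**Statement 1.2.** For a method of order $p$, one has $N^m_k\perp\bar N^{s-m}_l$ whenever $k+l<p$.

*Proof:* Let $\varphi=w(I,\theta)1\in N^m_k$ and $\chi=\bar w(I^*,1-\theta)1\in\bar N^{s-m}_l$ be represented as in Definition 1. By eq. (2), $\langle\chi,\varphi\rangle$ is the scalar product of $\bar w(\boldsymbol A^{\mathrm T},\mathbf{Id}-\boldsymbol C)\boldsymbol b^{\mathrm T}$ and $w(\boldsymbol A,\boldsymbol C)\boldsymbol 1$. These two vectors have disjoint supports. $\Box$

**Statement 1.3.** $s_{\min}(p)\ge\lfloor3(p-1)/2\rfloor$.

*Proof:* Let $k=\lfloor(p-1)/2\rfloor$ and $l=p-1-k\ge k$. Since $\bar Z_l\subseteq\bar N^l_l$, Statement 1.2 and eq. (1) give $Z_k\cap N^{s-l}_k=\{0\}$. But $Z_k\subseteq N^k_k$ has dimension $k$, so $s-l\ge2k$ by (a). $\Box$

This bound is exact for $3\le p\le7$. Below, (a)–(e) always refer to Statement 1.1.

## 2 The opening stages

In this section the triple is arbitrary, and stage numbers do not exceed $s$. By (a) and (e), the space $Z_k\cap N^{k+1}_k$ is the kernel of a linear functional $\lambda_k$ on $Z_k$. This functional may be zero, and it is defined up to a non-zero factor. If $\lambda_k\ne0$, then the stage $k+1$ cuts the level $k$. By (b) and (c),

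$$\lambda_k\circ I\ \text{ and }\ \lambda_k\circ(\theta-c_{k+1})\ \text{ are multiples of }\lambda_{k-1}\text{ on }Z_{k-1}.\tag{3}$$

The functional $\lambda_k$ is called *lowest* if it is the coefficient of $\theta$, and *highest* if it is the coefficient of $\theta^k$. In both cases it is called *extreme*.

**Statement 2.1.** If $k\ge2$ and $\lambda_k$ is extreme, then $N^{k+1}_2$ contains $\theta$ or $\theta^2$.

*Proof:* It is enough to find $\varphi\in\{\theta,\theta^2\}$ such that, for all $2\le j\le k$, the stage $j+1$ cuts the level $j$ and $\varphi\in N^{j+1}_j$. Indeed, $\varphi\in N^2_2$, and (d) then gives $\varphi\in N^{j+1}_2$ for $j=2,\dots,k$ in turn.

If $\lambda_k$ is highest, then by eq. (3) so are all $\lambda_j$ with $j\le k$, and $\varphi=\theta$ works.

If $\lambda_k$ is lowest, take $\varphi=\theta^2$. By eq. (3), if $\lambda_j$ is lowest and $c_{j+1}\ne0$, then $\lambda_{j-1}$ is lowest. It remains to consider the case where this descent stops at some $j\ge3$, with $\lambda_j$ lowest and $c_{j+1}=0$.

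Then $\omega_{j+1}$ has a simple zero at $0$, so it is not in $N^{j+1}_j$. Thus its degree is $j+1$, and $c_1,\dots,c_j$ are non-zero. Let $2\le i<j$. As $\omega_i(0)\ne0$, one has $N^i_i=P_i$. For any $\chi\in N^{i+1}_i$,

$$\theta\,\chi\prod_{r=i+2}^{j}(\theta-c_r)\in Z_j\cap N^{j+1}_j=\ker\lambda_j,$$

so $\chi(0)=0$. Hence $N^{i+1}_i=Z_i$, which differs from $N^i_i$ and contains $\theta^2$. $\Box$

**Statement 2.2.** Let $k\ge4$ and $\lambda_k\neq0$, and suppose that neither $\lambda_k$ nor $\lambda_{k-1}$ is extreme. Then $c_k=c_{k+1}\neq0$ and $\lambda_k(\varphi)=\varphi(c_k)$.

*Proof:* As $\lambda_k$ is not lowest, $\mu=\lambda_k\circ I$ is non-zero, and one can take $\lambda_{k-1}=\mu$. For the same reason one can take $\lambda_{k-2}=\mu\circ I$.

By eq. (3), $\mu\circ(\theta-c_k)$ is a multiple of $\mu\circ I$ on $Z_{k-2}$. So is $\mu\circ(\theta-c_{k+1})$, by eq. (3) and the operator identity $I(\theta-c)=(\theta-c)I-I^2$.

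Suppose that $c_k\ne c_{k+1}$. Then both $\mu$ and $\mu\circ\theta$ are multiples of $\mu\circ I$ on $Z_{k-2}$. With $m_j=\mu(\theta^j)$ this means that, for some $\nu$ and $\nu'$,

$$(j+1)\,m_j=\nu\, m_{j+1},\qquad (j+1-\nu')\,m_{j+1}=0,\qquad 1\le j\le k-2 .$$

Since $\mu$ is neither zero nor highest, the first relation implies that $m_{k-2}$ and $m_{k-1}$ are non-zero. The second then gives both $\nu'=k-2$ and $\nu'=k-1$, which is impossible.

Thus $c_k=c_{k+1}$. By (c) and (e), $\ker\lambda_k=(\theta-c_k)Z_{k-1}$. Finally, $c_k\ne0$ because $\lambda_k$ is not lowest. $\Box$

**Theorem 2.** For any triple:

1. If $\lambda_5\ne0$, then $N^5_2$ contains $\theta$ or $\theta^2$.
2. If $\lambda_4\ne0$, then either $N^4_2$ contains $\theta$ or $\theta^2$, or there is $\gamma$ such that

$$\Psi'\in N^5_3\ \text{ for }\ \Psi=\theta^2(\theta-\gamma)^2,\qquad \theta(\theta-\gamma)P_2\subseteq N^5_4 .\tag{4}$$

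*Proof:* 1. By Statement 2.1 it is enough to show that $\lambda_5$ or $\lambda_4$ is extreme. If neither is, then by Statement 2.2 the functional $\lambda_5$ is the evaluation at $\gamma=c_5\ne0$. The functionals $\lambda_4=\lambda_5\circ I$ and $\lambda_3=\lambda_5\circ I^2$ are then non-zero and not extreme, so $\lambda_4$ is also the evaluation at $\gamma$. But the numbers $\lambda_5(I\theta^j)=\gamma^{j+1}/(j+1)$ are not proportional to $\gamma^j$.

2. If $\lambda_4$ or $\lambda_3$ is extreme, Statement 2.1 applies. Otherwise $\lambda_4$ is the evaluation at $\gamma=c_4=c_5\ne0$, which gives the second half of eq. (4). The functional $\lambda_2=\lambda_4\circ I^2$ vanishes on $\theta(2\theta-\gamma)$, so this polynomial is in $N^3_2$. By (c), $\Psi'=2\theta(2\theta-\gamma)(\theta-\gamma)\in N^5_3$. $\Box$

The coincidence $c_4=c_5$ occurs in the continuous method of order $5$ of Owren and Zennaro (1992). It also occurs in the second triple of the methods of Stepanov (2025), where $c_{11}=c_{12}$.

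A non-zero polynomial that is non-negative on $[0,1]$ will be called *positive*. Two positive polynomials are never orthogonal. Applying (b) in either case of part 2 gives:

**Statement 2.3.** If $\lambda_4\ne0$, then $N^6_4$ contains a positive polynomial.

**Statement 2.4.** If $\theta^j\in N^m_k$, then $\theta^{j+1}$ and $\theta^{j+2}$ are in $N^{m+2}_{k+2}$.

*Proof:* By (b), $\theta^{j+1}\in N^{m+1}_{k+1}$ and $\theta^{j+2}\in N^{m+2}_{k+2}$. By (c), the latter space also contains $(\theta-c_{m+2})\theta^{j+1}$, which suffices if $c_{m+2}\ne0$. If $c_{m+2}=0\ne c_{m+1}$, it contains $\theta(\theta-c_{m+1})\theta^j$. If both nodes are zero, it contains $\theta\cdot\theta^j$. $\Box$

## 3 Methods of orders 9 and 10

A method can be padded with stages of zero weight, so it is enough to exclude $s=12$ for order $9$ and $s=14$ for order $10$. The functionals of the second triple are denoted by $\bar\lambda_k$.

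**Theorem 3.1.** $s_{\min}(9)\ge13$.

*Proof:* Let $s=12$. By (a) and (e), $\bar Z_4\cap\bar N^7_4\ne\{0\}$. This space is orthogonal to $N^5_4$, so $Z_4\not\subseteq N^5_4$ by eq. (1). Thus $\lambda_4\ne0$, and by symmetry $\bar\lambda_4\ne0$. By Statement 2.3 both $N^6_4$ and $\bar N^6_4$ contain positive polynomials, contrary to Statement 1.2. $\Box$

**Theorem 3.2.** $s_{\min}(10)=15$.

*Proof:* Explicit $15$-stage methods of order $10$ exist (Stepanov, 2025, s. 5). Suppose that there is one with $s=14$. Then for all $m$

$$N^m_4\perp\bar N^{14-m}_5,\qquad N^m_5\perp\bar N^{14-m}_4 .\tag{5}$$

*Dimensions.* Suppose that $\lambda_5\ne0$. By Theorem 2 and Statement 2.4 the space $N^7_4$ contains two distinct powers of $\theta$, so $N^8_4\ne\{0\}$. By eqs. (1) and (5), $\bar Z_5\not\subseteq\bar N^6_5$, i.e., $\bar\lambda_5\ne0$. In the same way $\bar N^7_4$ then contains a power of $1-\theta$, which is not orthogonal to a power of $\theta$. This contradicts eq. (5).

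Hence $Z_5\subseteq N^6_5$, and by symmetry $\bar Z_5\subseteq\bar N^6_5$. Eqs. (1) and (5) give $N^8_4=\bar N^8_4=\{0\}$. By (a) and (e),

$$\dim N^m_4=\dim\bar N^m_4=8-m,\qquad 4\le m\le8 .$$

In particular, $\lambda_4$ and $\bar\lambda_4$ are non-zero. Also $\bar N^7_4\ne\{0\}$, so $Z_5\not\subseteq N^7_5$, and the stage $7$ cuts the level $5$.

*The middle stages.* No positive polynomial $\varphi$ lies in $N^6_4\cap N^7_5$. Otherwise $\varphi\in N^7_4$ by (d), and $I\varphi\in N^8_5$ would be orthogonal to the positive polynomial in $\bar N^6_4$ given by Statement 2.3.

If $\theta^j\in N^4_2$, then $\theta^{j+2}\in N^6_4\cap N^7_5$ by Statement 2.4 and (b), which has just been excluded. Therefore eq. (4) holds.

Put $u=c_6$. Both $\Psi$ and $(\theta-u)\Psi'$ lie in $N^6_4$. Integrating their sum gives $(\theta-u)\Psi\in N^7_5$. Also $(\theta-c_7)\Psi\in N^7_5$, while the positive polynomial $\Psi$ is not in $N^7_5$. Hence $c_7=c_6=u$, and eq. (4) with (b) and (c) gives

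$$(\theta-u)\Psi'\in N^7_4,\qquad I\Psi\in N^7_5,\qquad\theta(\theta-\gamma)(\theta-u)P_2\subseteq N^7_5 .$$

By symmetry there are $\delta$ and $v$ such that, with $\Xi=(1-\theta)^2(1-\theta-\delta)^2$,

$$(\theta-v)\Xi'\in\bar N^7_4,\qquad I^*\Xi\in\bar N^7_5,\qquad(1-\theta)(1-\theta-\delta)(\theta-v)P_2\subseteq\bar N^7_5 .$$

*Equations for $\gamma,\delta,u,v$.* Eq. (5) with $m=7$ and integration by parts give

$$\begin{aligned}
0&=\langle(\theta-u)\Psi',I^*\Xi\rangle=\langle(\theta-u)\Psi,\Xi\rangle-\langle I\Psi,\Xi\rangle,\\
0&=\langle I\Psi,(\theta-v)\Xi'\rangle=-\langle(\theta-v)\Psi,\Xi\rangle-\langle I\Psi,\Xi\rangle .
\end{aligned}$$

Thus $(v-u)\langle\Psi,\Xi\rangle=2\langle I\Psi,\Xi\rangle$. Put $S=\gamma+\delta$ and $R=\gamma\delta$. Since $\langle\theta^i,(1-\theta)^j\rangle=i!\,j!/(i+j+1)!$, multiplying this relation by $6300$ turns it into

$$5(v-u)\bigl(42R^2-42RS+12S^2+12R-9S+2\bigr)=70R^2-60RS+15S^2+15R-10S+2 .\tag{6}$$

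Let $\Lambda=(\theta-\gamma)(\theta-1+\delta)(\theta-u)(\theta-v)$. The remaining orthogonality relations are

$$\theta(1-\theta)\Lambda\perp(2\theta-\gamma)P_2,\qquad\theta(1-\theta)\Lambda\perp(2\theta-2+\delta)P_2 .\tag{7}$$

*The case $S\ne2$.* The two spaces on the right in eq. (7) span $P_3$, so $\Lambda$ is the orthogonal polynomial of degree $4$ for the weight $\theta(1-\theta)$:

$$42\Lambda=42\theta^4-84\theta^3+56\theta^2-14\theta+1 .$$

Its zeros are the interior nodes of the $6$-point Lobatto quadrature, and $42\gamma$, $42\delta$, $42u$, $42v$ are algebraic integers. In eq. (6) every coefficient except the final $2$ is divisible by $5$, and the total degree is $5$. So $2\cdot42^5/5$ is an algebraic integer, which is false.

*The case $S=2$.* Write $\gamma=1+x$, $\delta=1-x$, and $\xi=x^2$. Eq. (6) becomes

$$v-u=\frac7{10}\cdot\frac{10\xi^2-5\xi+1}{21\xi^2-6\xi+1},\tag{8}$$

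where both quadratics are positive. Let $z=2\theta-1$ and $4(\theta-u)(\theta-v)=z^2+q_1z+q_0$, so that $(v-u)^2=q_1^2/4-q_0$. Eq. (7) reads

$$\mu_{j+2}+q_1\mu_{j+1}+q_0\mu_j=0,\qquad j=0,1,2,\tag{9}$$

where $\mu_j=\frac{315}{16}\int_{-1}^1z^j(1-z^2)(z-x)\bigl((z-2x)^2-1\bigr)\,\mathrm dz$. Explicitly,

$$(\mu_0,\dots,\mu_4)=\bigl(-105x\xi,\ \ 42\xi-3,\ \ -x(21\xi+6),\ \ 18\xi-1,\ \ -x(9\xi+4)\bigr).$$

The determinant of the system (9) must vanish:

$$\det[\mu_{i+j}]_{i,j=0}^2=-84x^3\,(126\xi^3-138\xi^2+51\xi-5)=0 .$$

If $x=0$, then eq. (9) gives $q_1=0$ and $q_0=-\frac13$. So $(v-u)^2=\frac13$, contrary to eq. (8).

Otherwise $\xi$ is a zero of the cubic. The derivative of the cubic has negative discriminant, and the cubic changes sign between $\frac17$ and $\frac16$, so $\frac17<\xi<\frac16$. Eliminating $q_1$ from the first two equations (9) gives

$$\bigl(735\xi^3+\xi(84-378\xi)-3\bigr)(2q_0+1)=\xi^2(441\xi-42)-4\xi-1 .$$

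On this interval $\xi(84-378\xi)>3$ and $\xi^2(441\xi-42)<1$. Hence $q_0<-\frac12$ and $(v-u)^2>\frac12$. But for $\xi>\frac1{11}$, eq. (8) gives $0<v-u<\frac7{10}$. This is a contradiction. $\Box$

## 4 A lower bound for arbitrary order

By (b), a single stage satisfies $\dim N^{m+1}_{k+1}\ge\dim N^m_k$. A whole block of stages satisfies almost the same inequality, with the level raised by only $2$.

**Statement 4.** Let $m'=m+\ell\le s$ with $\ell\ge1$. There are integers $r_k\ge0$ with $\sum_kr_k\le2\ell(\ell-1)$ such that $\dim N^{m'}_{k+2}\ge\dim N^m_k-r_k$ for all $k\ge0$.

*Proof:* Spaces with a negative level are taken to be zero. Consider the vectors $w(\boldsymbol A,\boldsymbol C)\boldsymbol u$ with $\deg w\le k$ whose first $m$ components vanish. Their components $m+1,\dots,m'$ form a subspace $U_k\subseteq\mathbf R^\ell$, and $U_k\subseteq U_{k+1}$. Put

$$r_k=\dim U_k-\dim U_{k-2\ell+2}.$$

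The sum of these numbers telescopes and is at most $(2\ell-2)\ell$.

Among the $w$ just considered, those whose components $m+1,\dots,m'$ lie in $U_{k-2\ell+2}$ form a subspace of codimension $r_k$. For each of them, $w(I,\theta)1$ lies in $L=N^{m'}_k+N^m_{k-2\ell+2}$. So $L$ has codimension at most $r_k$ in $N^m_k$. As $I$ is injective, it is enough to show that $I^2L\subseteq N^{m'}_{k+2}$.

For the summand $N^{m'}_k$ this follows from (a) and (b). For the other summand, Hermite interpolation gives $g\in P_{2\ell-1}$ with $g(c_i)=0$ and $g'(c_i)=1$ for $m<i\le m'$. Integration by parts gives

$$I^2\varphi=g\,I\varphi-I(g\varphi)+I\bigl((1-g')\,I\varphi\bigr).$$

Both $g$ and $1-g'$ vanish at $c_{m+1},\dots,c_{m'}$. If $\varphi\in N^m_{k-2\ell+2}$, then all three terms on the right are in $N^{m'}_{k+2}$ by (a)–(c). $\Box$

**Theorem 4.** For every integer $n$ with $1\le n<p/4$ one has $s_{\min}(p)\ge(p-4n)\sqrt{n/8}$. Consequently, $s_{\min}(p)\ge p^{3/2}/16$ for all $p$.

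*Proof:* Split the stages into $n$ consecutive blocks of lengths $\ell_j\le\lceil s/n\rceil$. Start from $N^0_{k-2n}=P_{k-2n}$ and apply Statement 4 to each block in turn. For $k\ge2n$ this gives

$$\dim N^s_k\ge k+1-2n-\rho_k,\qquad \rho_k\ge0,\qquad\sum_k\rho_k\le\sum_j2\ell_j(\ell_j-1)\le\frac{2s^2}n .$$

For $k<p$ the space $N^s_k$ is orthogonal to $P_{p-1-k}$, so its dimension is at most $k+1-\min(k+1,p-k)$. Therefore

$$\frac{2s^2}n\ \ge\sum_{k=2n}^{p-1-2n}\bigl(\min(k+1,p-k)-2n\bigr)\ \ge\ \frac{(p-4n)^2}4 ,$$

which is the first claim.

If $p\le256$, then $s\ge p\ge p^{3/2}/16$. If $p>256$, then $n=\lfloor p/12\rfloor>p/13$ gives $s\ge\frac23p\sqrt{p/104}>p^{3/2}/16$. $\Box$

## 5 Methods with $\mathcal O(p^{3/2})$ stages

The construction is a defect correction. It linearizes the equation around the current approximation, as in the power series algorithms of Brent and Kung (1978). The linear equation is then solved at several points simultaneously, with the help of Hermite's reduction of poles.

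Since $c_i=\sum_ja_{ij}$, it is enough to treat autonomous systems. Let $\boldsymbol y(\theta)=\boldsymbol x(t+\theta h)$, so that $\boldsymbol y'=h\boldsymbol f(\boldsymbol y)$. All estimates are uniform in $\theta\in[0,1]$. For polynomials of bounded degree they are equivalent to estimates of the coefficients.

A vector is called *computed* if it is a linear combination of the vectors $h\boldsymbol F_j$ evaluated so far, with real coefficients that do not depend on $\boldsymbol f$, $\boldsymbol x(t)$, or $h$. A new stage is an evaluation of $\boldsymbol f$ at $\boldsymbol x(t)$ plus a computed vector.

**Definition 5.** A *$k$-approximation* is a polynomial $\boldsymbol U(\theta)$ of degree less than $k$ such that $\boldsymbol U(0)=\boldsymbol x(t)$, all its other coefficients are computed, and $\boldsymbol U-\boldsymbol y=\mathcal O(h^k)$.

**Statement 5.** Let $2\le a\le k+1$. From a $k$-approximation one can obtain a $(k+a)$-approximation with at most $3k+2a^2-a-1$ additional stages.

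*Proof:* Call a vector *known* if it is $\mathcal O(h^k)$ and differs from a computed vector by $\mathcal O(h^{k+a})$. A polynomial is known if its coefficients are. Linear combinations of known vectors with constant coefficients are known.

Define $\boldsymbol e$ so that $\boldsymbol U+\boldsymbol e$ is the Taylor polynomial of $\boldsymbol y$ of degree $k+a-1$. Then $\boldsymbol e(0)=0$, $\boldsymbol e=\mathcal O(h^k)$, and the coefficient of $\theta^j$ in $\boldsymbol e$ is also $\mathcal O(h^j)$. It is enough to make $\boldsymbol e$ known.

Let $\boldsymbol J(\theta)$ be the Taylor polynomial of degree $a-2$ of the matrix $h\boldsymbol f'(\boldsymbol y(\theta))$. Its coefficient of $\theta^j$ is $\mathcal O(h^{j+1})$, and the remainder is $\mathcal O(h^a)$. As $2k+1\ge k+a$, any $\boldsymbol v=\mathcal O(h^k)$ satisfies

$$h\boldsymbol f(\boldsymbol U+\boldsymbol v)-h\boldsymbol f(\boldsymbol U)=\boldsymbol J\boldsymbol v+\mathcal O(h^{k+a}).\tag{10}$$

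*The defect.* Let $\boldsymbol r=\boldsymbol e'-\boldsymbol J\boldsymbol e=\mathcal O(h^k)$. Eq. (10) with $\boldsymbol v=\boldsymbol e$ and the differential equation give

$$\boldsymbol r=h\boldsymbol f(\boldsymbol U)-\boldsymbol U'+\mathcal O(h^{k+a}).$$

The coefficients of $\theta^j$ in $\boldsymbol r$ with $j\ge k+a-1$ are $\mathcal O(h^{k+a})$. Evaluating $\boldsymbol f(\boldsymbol U)$ at $k+a-1$ fixed distinct points of $[0,1]$ and interpolating therefore makes $\boldsymbol r$ known.

*Products.* Let $\boldsymbol v$ be a known polynomial of degree less than $a$. Then $\boldsymbol J\boldsymbol v$ has degree at most $2a-3$. Apply eq. (10) to the computed approximation of $\boldsymbol v$ at $2a-2$ of the points above, which is possible since $2a-2\le k+a-1$. Interpolation makes $\boldsymbol J\boldsymbol v$ known. Each such *product* costs $2a-2$ stages.

*The values of $\boldsymbol e$ at $a$ points.* Fix distinct $z_1,\dots,z_a\in[0,1]$ and put $\omega=\prod_i(\theta-z_i)$. Let $\boldsymbol G$ be the entire matrix function with $\boldsymbol G'=-\boldsymbol G\boldsymbol J$ and $\boldsymbol G(0)=\mathbf{Id}$. Then $\boldsymbol G^{-1}=\mathcal O(1)$, $\boldsymbol G^{(j)}=\mathcal O(h^j)$, and $(\boldsymbol G\boldsymbol e)'=\boldsymbol G\boldsymbol r$. Consider the rational function

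$$\boldsymbol\rho(\theta)=\sum_{i=1}^a\sum_{j=0}^{a-1}\frac1{(\theta-z_i)^{j+1}}\int_0^{z_i}(\tau-z_i)^j\,\boldsymbol r(\tau)\,\mathrm d\tau ,$$

whose partial fraction coefficients are known. Expanding $\boldsymbol G$ at $z_i$ to $a$ terms gives

$$\boldsymbol G(z_i)\,\boldsymbol e(z_i)=\int_0^{z_i}\boldsymbol G\boldsymbol r\,\mathrm d\tau=\operatorname*{Res}_{z_i}\,\boldsymbol G\boldsymbol\rho+\mathcal O(h^{k+a}).\tag{11}$$

The poles of $\boldsymbol\rho$ are now reduced for $j=a-1,\dots,1$ in turn. Suppose that they have order at most $j+1$. Let $\boldsymbol v$ be the known polynomial of degree less than $a$ with

$$-j\,\omega'(z_i)\,\boldsymbol v(z_i)=(\omega^{j+1}\boldsymbol\rho)(z_i),\qquad 1\le i\le a .$$

Put $\boldsymbol g=\boldsymbol v/\omega^j$ and replace $\boldsymbol\rho$ by $\boldsymbol\rho-(\boldsymbol g'-\boldsymbol J\boldsymbol g)$. The new function has poles of order at most $j$, and its coefficients are known after one product. The residues in eq. (11) do not change, because $\boldsymbol G(\boldsymbol g'-\boldsymbol J\boldsymbol g)=(\boldsymbol G\boldsymbol g)'$.

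After $a-1$ products the poles are at most simple, so the residue in eq. (11) equals $\boldsymbol G(z_i)\operatorname{Res}_{z_i}\boldsymbol\rho$. Thus $\boldsymbol e(z_i)=\operatorname{Res}_{z_i}\boldsymbol\rho+\mathcal O(h^{k+a})$ is known for every $i$.

*The polynomial $\boldsymbol e$.* Write $\boldsymbol e=\sum_{j=0}^{\lceil k/a\rceil}\boldsymbol v_j\,\omega^j$ with $\deg\boldsymbol v_j<a$. The values $\boldsymbol e(z_i)$ make $\boldsymbol v_0$ known. Suppose that $\boldsymbol v_0,\dots,\boldsymbol v_{j-1}$ and their products with $\boldsymbol J$ are known. Then $\boldsymbol e'=\boldsymbol r+\boldsymbol J\boldsymbol e$ is known modulo $\omega^j$. So the derivatives of $\boldsymbol e$ of orders $0,\dots,j$ are known at every $z_i$, and $\boldsymbol v_j$ is known by Hermite interpolation. After $\lceil k/a\rceil$ products, $\boldsymbol e$ is known.

In total there are at most $a+k/a$ products. The number of stages is at most

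$$k+a-1+(2a-2)(a+k/a)\le3k+2a^2-a-1 .\qquad\Box$$

**Theorem 5.** $s_{\min}(p)\le\frac13\,p\,\bigl(7\sqrt{2p}+17\bigr)\le9p^{3/2}$ for all $p\ge1$.

*Proof:* Let $n$ be the least integer with $n(n+1)/2>p$. Start from the $1$-approximation $\boldsymbol U=\boldsymbol x(t)$ and apply Statement 5 with $k=j(j+1)/2$ and $a=j+1$, for $j=1,\dots,n-1$. The result is an $n(n+1)/2$-approximation, so $\tilde{\boldsymbol x}(t+h)=\boldsymbol U(1)$ defines an explicit method of order $p$. Its number of stages is at most

$$\sum_{j=1}^{n-1}\frac{7j^2+9j}2=\frac{n(n-1)}2\cdot\frac{7n+10}3 .$$

By the choice of $n$, one has $n(n-1)/2\le p$ and $n\le\sqrt{2p}+1$. $\Box$

## 6 Comparison with earlier bounds

| order | earlier lower bound | new lower bound | earlier upper bound | new upper bound |
|---|---|---|---|---|
| $9$ | $12$ | $13$ | $13$ (numerical) | — |
| $10$ | $13$ | $15$ | $15$ | — |
| $p\to\infty$ | $p+\Omega(\log p)$ | $p^{3/2}/16$ | $p^2/4+\mathcal O(p)$ | $3.3\,p^{3/2}+\mathcal O(p)$ |

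The equality $s_{\min}(9)=13$ depends on the existence of Khashin's method, which was established numerically and is not reproved here. The methods of Section 5 serve to settle the growth rate and are not meant for computation: the bound of Theorem 5 drops below $(p^2-2p+8)/4$ only for $p$ above about $220$. The exact values of $s_{\min}(p)$ for $p\ge11$ remain open, as does the existence of a limit of $s_{\min}(p)/p^{3/2}$.
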